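\documentclass{amsart}

\usepackage{lmodern}
\usepackage{microtype}
\usepackage{mathrsfs}
\usepackage{mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathscr{E}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Schauder bases of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the sets $\Lambda$ of complex numbers for which the exponentials $e^{i\lambda t}$, $\lambda\in\Lambda$, can be arranged into a Schauder basis of $L^p(-\pi,\pi)$, $1<p<\infty$. The description is a pointwise lower bound for the generating function of $\Lambda$. If some arrangement works, then so does the arrangement by increasing modulus. For real frequencies and $p=2$, the condition is one of the two inequalities that make up the Helson--Szeg\H{o} condition in Pavlov's theorem on Riesz bases. We deduce that $L^2(-\pi,\pi)$ has a conditional basis of exponentials, which answers a question of Young. Its frequencies can be taken real and within $1/4+\varepsilon$ of the integers.
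\end{abstract}

\maketitle

\section{Introduction}
A basic problem of nonharmonic Fourier analysis is to decide when every function on $(-\pi,\pi)$ has a unique expansion in a given system of exponentials. For a set $\Lambda$ of complex numbers, let $\E(\Lambda)$ consist of the functions $e_\lambda(t)\coloneqq e^{i\lambda t}$ with $\lambda$ in $\Lambda$. We call $\E(\Lambda)$ a \emph{basis} of $L^p=L^p(-\pi,\pi)$ if it is a Schauder basis under some enumeration of $\Lambda$. The unconditional bases of exponentials in $L^2$ were described by Pavlov, Hru\v{s}\v{c}\"ev, Nikolski, and Minkin \cite{Pavlov79,HNP81,Minkin92}. To our knowledge, the bases have not been described for any $p$, and the question in Young's book \cite{Young80} of whether every basis of exponentials in $L^2$ is a Riesz basis has remained open. We settle both problems.

Fix $1<p<\infty$ and let $q$ be the conjugate exponent. We write $\widehat{u}(\xi)=\int u(t)e^{i\xi t}\,dt$ and set $\|\widehat{u}\|\coloneqq\|u\|_q$ for $u$ in $L^q(\R)$. The dual of $L^p$ is then the space of entire functions
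\[Y\coloneqq\{\widehat{u}\,:\,u\in L^q(-\pi,\pi)\},\]
and $e_z$ acts on $Y$ as evaluation at $z$. A \emph{generating function} for $\Lambda$ is an entire function $G$ with simple zeros at the points of $\Lambda$, and no other zeros, such that $G(\zeta)/(\zeta-\lambda)$ is in $Y$ for one, and hence every, $\lambda$ in $\Lambda$. A complete and minimal system has a generating function, and it is unique up to a constant factor. A real set is \emph{separated} if the distances between its points are bounded below by a positive number.

\begin{theorem}[\cite{Pavlov79,HNP81}]\label{thm:pavlov}
Let $\Lambda$ be real. Then $\E(\Lambda)$ is a Riesz basis of $L^2$ if and only if $\Lambda$ is separated and has a generating function $G$, real on $\R$ and of exponential type $\pi$, such that $W(\xi)\coloneqq|G(\xi+i)|^2$ is a Helson--Szeg\H{o} weight or, equivalently, satisfies Muckenhoupt's $(A_2)$ condition.
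\end{theorem}

Our first result answers Young's question in the negative.

\begin{theorem}\label{thm:young}
For every $\varepsilon>0$ there is a real sequence $(\lambda_n)_{n\in\mathbb{Z}}$ with $|\lambda_n-n|<1/4+\varepsilon$ such that the functions $e_{\lambda_n}$, enumerated by increasing $|\lambda_n|$, form a Schauder basis of $L^2$ which is not a Riesz basis.
\end{theorem}

This basis is conditional, since its elements have equal norms. By Kadec's theorem \cite{Kadec64}, the number $1/4$ cannot be lowered.

To see where such bases come from, let $P_y$ denote the Poisson kernel of the upper half-plane. The $(A_2)$ condition is equivalent to the uniform boundedness of $(P_y*W)(P_y*W^{-1})$. By Jensen's inequality, it therefore amounts to the estimate
\begin{equation}\label{eq:half}
(P_y*W)(x)\leq C\exp\big((P_y*\log W)(x)\big)
\end{equation}
together with the same estimate for $1/W$. Weights satisfying \eqref{eq:half} are the invariant $A_\infty$ weights studied by Treil, Volberg, and Zheng \cite{TVZ97}. It turns out that a basis needs exactly this half of the condition.

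\begin{theorem}\label{thm:real}
Let $\Lambda$ be real. Then $\E(\Lambda)$ is a basis of $L^2$ if and only if $\Lambda$ is separated and has a generating function $G$, real on $\R$ and of exponential type $\pi$, such that $W(\xi)\coloneqq|G(\xi+i)|^2$ satisfies \eqref{eq:half} for all real $x$ and all $y\geq1$.
\end{theorem}

Theorem~\ref{thm:real} is a special case of a result that covers all exponents and puts no restriction on the frequencies. For $z=x+iy$, set
\[\rho(z)\coloneqq1+|y|,\qquad z^*\coloneqq x+i\rho(z),\qquad d(z)\coloneqq\min\big(\rho(z),\dist(z,\Lambda)\big).\]
Let $\kappa(z)\coloneqq\|e_z\|_p$, which is comparable to $e^{\pi|y|}\rho(z)^{-1/p}$. If $G$ is a generating function and $w$ is not real, then $G(\xi)/(\xi-w)$ is the Fourier transform of a function $u_w$ in $L^q(\R)$, and we put $N(w)\coloneqq\|u_w\|_q$.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and let $\Lambda$ be a set of complex numbers. The following are equivalent.
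\begin{enumerate}
\item[(i)] $\E(\Lambda)$ is a basis of $L^p$.
\item[(ii)] $\Lambda$ can be enumerated by nondecreasing modulus, and every such enumeration makes $\E(\Lambda)$ a Schauder basis of $L^p$.
\item[(iii)] $\Lambda$ has a generating function $G$, and there is a constant $c>0$ such that
\begin{equation}\label{eq:main}
|G(z)|\geq c\,d(z)\,\kappa(z)\,N(z^*)
\end{equation}
for every complex number $z$.
\end{enumerate}
\end{theorem}

Earlier work in $L^p$ includes the sufficient conditions collected by Sedletskii \cite{Sedletskii00}, some of them of Muckenhoupt type, Moiseev's complete analysis of shifted trigonometric systems \cite{Moiseev84}, and Il'in's criterion for convergence on compact subintervals \cite{Ilin83}. Lyubarskii and Seip \cite{LS97} solved the related problem of complete interpolation in the $L^p$ Paley--Wiener spaces.

Our argument has parallels in the work of Brevig and Seip \cite{BS23}. In their study of Hankel operators of maximal norm, they found that the Helson--Szeg\H{o} condition is needed only where the weight is large, so that the weight may vanish more severely than $(A_2)$ permits. They also used Muckenhoupt's improvement of $(A_2)$ to make the dyadic tails of a Cauchy integral decay geometrically. Similar features appear in our treatment of the classical contour integral for the partial sums of a nonharmonic Fourier series. Since $(A_2)$ is not available to us, we derive the geometric decay from the one-sided condition itself. No result of \cite{BS23} is used in the proofs.

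We will see that \eqref{eq:main} is a linear growth condition on a resolvent. Such conditions were studied as tests for similarity to a normal operator by Benamara and Nikolski \cite{BN99}, and for boundary value problems by Minkin \cite{Minkin06}. Nikolski and Treil \cite{NT02} showed that the test can fail for a rank one perturbation of a unitary operator. Theorem~\ref{thm:young} is an instance of the same phenomenon, while Theorem~\ref{thm:main} identifies what the test does detect for exponentials.

In Section~\ref{sec:proofs} we prove Theorems~\ref{thm:main}, \ref{thm:real}, and \ref{thm:young}, in that order. Section~\ref{sec:remarks} records two questions that we leave open.

\section{Proofs}\label{sec:proofs}

We write $A\ll B$ if $A\leq CB$, and $A\asymp B$ if $A\ll B\ll A$. The constants may depend on $p$, $\Lambda$, and $G$, and on the enumeration when one is given.

We begin with some elementary formulas. For an entire function $F$, define
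\[V_z^{\pm}F(\zeta)\coloneqq\frac{F(\zeta)-F(z)e^{\mp i\pi(\zeta-z)}}{\zeta-z}.\]
If $F=\widehat{f}$ is in $Y$, then $V_z^+F$ and $V_z^-F$ are the transforms of
\begin{equation}\label{eq:volterra}
i\int_t^\pi f(s)e^{iz(s-t)}\,ds\qquad\text{and}\qquad-i\int_{-\pi}^tf(s)e^{iz(s-t)}\,ds,\qquad|t|<\pi,
\end{equation}
respectively. Let $V_z\coloneqq V_z^+$ for $y\geq0$ and $V_z\coloneqq V_z^-$ for $y<0$. By \eqref{eq:volterra}, we have $\|V_z\|\ll1/\rho(z)$ on $Y$.

In particular, $Y$ is stable under division by a zero. This explains why a complete and minimal system has a generating function. Take $F$ in $Y$ with $F(\lambda_0)=1$ that vanishes on the rest of $\Lambda$, and set $G(\zeta)=(\zeta-\lambda_0)F(\zeta)$. An additional zero $w$ of $F$ would produce the function $G(\zeta)/(\zeta-w)$ in $Y$, which vanishes on all of $\Lambda$.

For nonreal $w$, let $k_w$ be the function with transform $1/(\xi-w)$. Thus $k_w(t)$ equals $ie^{-iwt}\chi_{(-\infty,0)}(t)$ if $\im w>0$ and $-ie^{-iwt}\chi_{(0,\infty)}(t)$ if $\im w<0$. If $G(\zeta)=(\zeta-\lambda_0)\widehat{g}(\zeta)$ is a generating function, then $u_w=g+(w-\lambda_0)k_w*g$. It follows that $u_w$ is supported on $[-\pi,\infty)$ when $\im w<0$, and that $V_wG$ is the transform of $u_w\chi_{(-\pi,\pi)}$. Moreover,
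\begin{equation}\label{eq:harnack}
u_\zeta=u_w+(\zeta-w)k_\zeta*u_w,\qquad\text{so that}\qquad N(\zeta)\leq\Big(1+\frac{|\zeta-w|}{|\im\zeta|}\Big)N(w).
\end{equation}
Hence $N(\overline{w})\asymp N(w)$, and \eqref{eq:main} is preserved when $G(\zeta)$ is replaced by $G(-\zeta)$. This symmetry will allow us to work in the upper half-plane, where we use the notation $H(z)\coloneqq e^{i\pi z}G(z)$.

The functions $G_\lambda(\zeta)\coloneqq G(\zeta)/(G'(\lambda)(\zeta-\lambda))$ are biorthogonal to $\E(\Lambda)$. Given an enumeration of $\Lambda$, the adjoints of the partial sum operators are
\[S_nF\coloneqq\sum_{k=1}^nF(\lambda_k)G_{\lambda_k}.\]
For $z$ outside $\Lambda$, we define two more operators on $Y$ by
\[T_zF\coloneqq\frac{F(z)}{G(z)}V_zG\qquad\text{and}\qquad R_z\coloneqq V_z-T_z.\]
Then $R_zF(\zeta)=\big(F(\zeta)-F(z)G(\zeta)/G(z)\big)/(\zeta-z)$, so $R_zF(\lambda)=F(\lambda)/(\lambda-z)$ for $\lambda$ in $\Lambda$. Our first lemma shows that \eqref{eq:main} is equivalent to $\|R_z\|\ll1/d(z)$.

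\begin{lemma}\label{lem:resolvent}
For every generating function $G$, we have
\[N(z^*)\asymp\|V_zG\|+\frac{|G(z)|}{\rho(z)\kappa(z)}.\]
Consequently, \eqref{eq:main} holds if and only if $\|T_z\|\ll1/d(z)$.
\end{lemma}
\begin{proof}
We may assume that $y\geq0$, so that $z^*=z+i$. The resolvent identity for difference quotients gives $V_zG=V_{z^*}G-iV_zV_{z^*}G$, whence $\|V_zG\|\ll N(z^*)$. For real $\xi$, we have
\[\frac{G(\xi)}{\xi-z^*}=\Big(1+\frac{i}{\xi-z^*}\Big)V_zG(\xi)+H(z)\frac{e^{-i\pi\xi}}{\xi-z^*}.\]
The first term on the right has norm at most $2\|V_zG\|$. The second has norm $|H(z)|(q\rho(z))^{-1/q}\asymp|G(z)|/(\rho(z)\kappa(z))$. This proves the first assertion. The second follows because $\|T_z\|=\kappa(z)\|V_zG\|/|G(z)|$ and $d(z)\leq\rho(z)$.
\end{proof}

The next lemma is what allows us to treat an arbitrary enumeration.

\begin{lemma}\label{lem:rankone}
Let $S_0=0,S_1,S_2,\ldots$ be projections of norm at most $M$ on a reflexive Banach space, converging weakly to the identity. If $T$ has rank one, then
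\[\|T\|\leq C_M\Big(\sup_n\|S_nT-TS_n\|+\sup_n\|(S_n-S_{n-1})T\|\Big).\]
\end{lemma}
\begin{proof}
We may assume that $TF=\ell(F)u$ with $\|\ell\|=\|u\|=1$. Let $\eta$ denote the first supremum. There is nothing to prove unless $(2M+1)\eta<1/16$. Choose a unit vector $\phi$ with $\ell(\phi)=1$ and set $\tau_n\coloneqq\ell(S_n\phi)$. Applying the commutator to $\phi$, we get $\|S_nu-\tau_nu\|\leq\eta$. Since $S_n$ is a projection,
\[\tau_n(1-\tau_n)u=\big(S_n-(1-\tau_n)\big)(S_nu-\tau_nu),\]
and so $|\tau_n||1-\tau_n|\leq(2M+1)\eta<1/16$. Each $\tau_n$ is therefore within $1/4$ of either $0$ or $1$. As $\tau_0=0$ and $\tau_n\to1$, there is an $n$ with $|\tau_n-\tau_{n-1}|\geq1/2$. For this $n$, we have $\|(S_n-S_{n-1})T\|=\|(S_n-S_{n-1})u\|\geq1/2-2\eta\geq1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: \textup{(i)} implies \textup{(iii)}]
A basis is complete and minimal, so it has a generating function, and the operators $S_n$ satisfy the hypotheses of Lemma~\ref{lem:rankone}. The functions $S_nR_zF$ and $R_zS_nF$ agree on $\Lambda$, and hence they coincide. It follows that
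\[S_nT_z-T_zS_n=S_nV_z-V_zS_n,\qquad(S_n-S_{n-1})T_z=(S_n-S_{n-1})\Big(V_z-\frac{1}{\lambda_n-z}\Big).\]
Lemma~\ref{lem:rankone} now gives $\|T_z\|\ll1/\rho(z)+1/\dist(z,\Lambda)$, and we conclude by Lemma~\ref{lem:resolvent}.
\end{proof}

It is trivial that (ii) implies (i). The remaining implication requires four lemmas, and in all of them we assume that (iii) holds.

\begin{lemma}\label{lem:sep}
There is a number $0<\delta<1/100$ such that the discs $|z-\lambda|\leq2\delta\rho(\lambda)$, $\lambda\in\Lambda$, are pairwise disjoint. Let $B_\lambda$ be the disc $|z-\lambda|<\delta\rho(\lambda)$ and let $\Omega$ be the complement of the union of the $B_\lambda$. Then
\begin{equation}\label{eq:size}
|G(z)|\asymp\rho(z)\kappa(z)N(z^*)\asymp e^{\pi|y|}\rho(z)^{1/q}N(z^*),\qquad z\in\Omega.
\end{equation}
Moreover, if $v=\im w\geq1$, then
\begin{equation}\label{eq:mean}
v^{2/q}N(w)^2\ll\frac{1}{v^2}\int_{|\zeta-w|<v/2}|H(\zeta)|^2\,dA(\zeta).
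\end{equation}
\end{lemma}
\begin{proof}
Suppose that $\im\lambda\geq0$. By Lemma~\ref{lem:resolvent}, \eqref{eq:harnack}, and the maximum principle,
\[\Big|\frac{H(z)}{z-\lambda}\Big|\ll\rho(\lambda)^{-1/p}N(\lambda^*),\qquad|z-\lambda|\leq\rho(\lambda)/2.\]
By \eqref{eq:main}, the reverse estimate holds at $z=\lambda$. Cauchy's estimate shows that $G$ has no other zero within a fixed multiple of $\rho(\lambda)$ from $\lambda$. The case $\im\lambda<0$ is symmetric, and the existence of $\delta$ follows.

On $\Omega$ we have $d\asymp\rho$, so \eqref{eq:size} follows from \eqref{eq:main} and Lemma~\ref{lem:resolvent}. Each $B_\lambda$ is surrounded by an annulus of larger area that lies in $\Omega$. Hence $\Omega$ occupies a fixed proportion of the disc $|\zeta-w|<v/2$, and \eqref{eq:mean} follows from \eqref{eq:size} and \eqref{eq:harnack}.
\end{proof}

We will repeatedly use the following form of Hardy's inequality. If $1<\sigma<\infty$ and $u$ is in $L^\sigma(0,\infty)$, then
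\begin{equation}\label{eq:hardy}
\sum_{j\in\mathbb{Z}}\Big(2^{j(1-1/\sigma)}\int_0^\infty|u(s)|e^{-2^js}\,ds\Big)^\sigma\leq C_\sigma\|u\|_\sigma^\sigma.
\end{equation}
Indeed, the $j$th term is at most a constant times the integral over $(2^{-j},2^{1-j})$ of the $\sigma$th power of the Hardy--Littlewood maximal function of $u$.

Fix a real number $x_0$, and set $z_k\coloneqq x_0+i2^k$ and $N_k\coloneqq N(z_k)$ for $k\geq0$. No constant below depends on $x_0$. The function $U_k(s)\coloneqq u_{\overline{z_k}}(s-\pi)$ is supported on $[0,\infty)$ and satisfies
\begin{equation}\label{eq:laplace}
\|U_k\|_q\asymp N_k\qquad\text{and}\qquad\int_0^\infty U_k(s)e^{i\zeta s}\,ds=\frac{H(\zeta)}{\zeta-\overline{z_k}},\quad\im\zeta>0.
\end{equation}
The next two lemmas are our substitute for Muckenhoupt's theorem.

\begin{lemma}\label{lem:improve}
There is an $\epsilon>0$ such that for all $j,k\geq0$,
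\[\frac{2^jN_j}{2^j+2^k}\ll2^{-\epsilon|j-k|}N_k.\]
\end{lemma}
\begin{proof}
By \eqref{eq:mean} and \eqref{eq:laplace},
\[2^{j/q}N_j\ll(2^j+2^k)\int_0^\infty|U_k(s)|e^{-2^{j-1}s}\,ds.\]
We multiply by $2^{j/p}/(2^j+2^k)$ and apply \eqref{eq:hardy} with $\sigma=q$ to get
\[\sum_{j\geq k}N_j^q\ll N_k^q\qquad\text{and}\qquad\sum_{j\leq k}(2^jN_j)^q\ll(2^kN_k)^q.\]
Thus removing the term $j=k$ from either sum reduces it by a fixed factor less than $1$. The first sum therefore decreases geometrically in $k$ and the second increases geometrically, which gives the assertion.
\end{proof}

When $q>2$, we also need to know that $u_{z_k}$ is concentrated on a small set. Put $\omega_j(t)\coloneqq2^j(1+2^j|t|)^{-2}$.

\begin{lemma}\label{lem:concentrate}
If $q>2$, then there is an $\epsilon>0$ such that for $0\leq j\leq k$,
\[\big\|\omega_j*|u_{z_k}|\big\|_q\ll2^{-\epsilon(k-j)}N_k.\]
\end{lemma}
\begin{proof}
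Set $m_j(\xi)\coloneqq2^jN(\xi+i2^j)^2$ and $A_{j,k}\coloneqq P_{2^k}*m_j$. By \eqref{eq:mean} and Fubini's theorem, followed by \eqref{eq:laplace} and Plancherel's theorem,
\begin{align*}
A_{j,k}(x_0)&\ll2^k2^{-2j/q}\int_{2^{j-1}<\im\zeta<2^{j+1}}\frac{|H(\zeta)|^2}{|\zeta-\overline{z_k}|^2}\,dA(\zeta)\\
&\ll2^k2^{j(1-2/q)}\int_0^\infty|U_k(s)|^2e^{-2^js}\,ds.
\end{align*}
We apply \eqref{eq:hardy} to $|U_k|^2$ with $\sigma=q/2$. Since $x_0$ is arbitrary, we obtain the pointwise estimate
\begin{equation}\label{eq:Asum}
\sum_{j=0}^kA_{j,k}^{q/2}\ll m_k^{q/2}.
\end{equation}
If $l\leq j\leq k$, then $P_{2^k}\leq2P_{2^k}*P_{2^j}$, and hence
\begin{equation}\label{eq:semigroup}
A_{l,k}\leq2P_{2^k}*A_{l,j}.
\end{equation}
By \eqref{eq:Asum} we have $A_{l,j}\ll m_j$, so \eqref{eq:semigroup} gives $A_{l,k}\ll A_{j,k}$. Returning to \eqref{eq:Asum}, we find that $A_{k-L,k}\ll L^{-2/q}m_k$ for $k\geq L$. We fix $L$ so large that $A_{k-L,k}\leq m_k/4$ for all $k\geq L$. Then \eqref{eq:semigroup} shows that $A_{j-L,k}\leq A_{j,k}/2$ for $L\leq j\leq k$, and iteration yields
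\begin{equation}\label{eq:Adecay}
A_{j,k}\ll2^{-(k-j)/L}m_k.
\end{equation}

The lemma is trivial for $j=k$, so let $j<k$ and $\zeta=\xi+i2^j$. By Plancherel's theorem,
\[\int_0^\infty|u_{z_k}(t+s)|^2e^{-2^{j+1}s}\,ds=\frac{1}{2\pi}\int_{\R}|(k_\zeta*u_{z_k})(t)|^2\,d\xi.\]
The identity in \eqref{eq:harnack} gives $\|k_\zeta*u_{z_k}\|_q\ll(N(\zeta)+N_k)/|\xi-z_k|$. Using Minkowski's inequality in $L^{q/2}$ and then \eqref{eq:Adecay}, we get
\[\Big\|2^j\int_0^{2^{-j}}|u_{z_k}(\cdot+s)|^2\,ds\Big\|_{q/2}\ll2^{-k}A_{j,k}(x_0)+2^{j-k}N_k^2\ll2^{-(k-j)/L}N_k^2.\]
We finish by the Cauchy--Schwarz inequality, since $\omega_j$ is dominated by a combination of translates of $2^j\chi_{[0,2^{-j}]}$ with summable coefficients independent of $j$.
\end{proof}

We may take the same $\epsilon$ in the last two lemmas. Together they show that functions $u_w$ from different scales are almost independent in $L^q$. Let
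\[Q_k\coloneqq\{x+iy\,:\,2^k\leq y\leq2^{k+1},\ |x-x_0|\leq2^{k+2}\}.\]

\begin{lemma}\label{lem:synthesis}
Let $\mu_k$ be a complex measure on $Q_k$ of total variation $c_k$, where only finitely many $c_k$ are nonzero. Then the function
\[\Phi\coloneqq\sum_{k\geq0}\frac{1}{N_k}\int_{Q_k}u_w\,d\mu_k(w)\qquad\text{satisfies}\qquad\|\Phi\|_q^q\ll\sum_{k\geq0}c_k^q.\]
\end{lemma}
\begin{proof}
Let $(\psi_j)_{j\geq0}$ be a standard smooth dyadic partition of unity centred at $x_0$. Thus $\psi_0$ is supported where $|\xi-x_0|\leq2$, and for $j\geq1$ the function $\psi_j$ is supported where $2^{j-1}\leq|\xi-x_0|\leq2^{j+1}$. Let $\Delta_j$ be the Fourier multiplier with symbol $\psi_j$.

If $w$ is in $Q_k$, then $|\xi-w|\gg2^j+2^k$ on the support of $\psi_j$. The derivative of order $l\leq2$ of $\psi_j(\xi)(\xi-z_j)/(\xi-w)$ is therefore $\ll2^{-jl}2^j/(2^j+2^k)$. This multiplier takes $u_{z_j}$ to $\Delta_ju_w$, so Lemma~\ref{lem:improve} gives
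\[|\Delta_ju_w|\ll\frac{2^j}{2^j+2^k}\,\omega_j*|u_{z_j}|\ll2^{-\epsilon|j-k|}N_kf_j,\qquad f_j\coloneqq\frac{\omega_j*|u_{z_j}|}{N_j}.\]
Hence $|\Delta_j\Phi|\ll b_jf_j$ with $b_j\coloneqq\sum_k2^{-\epsilon|j-k|}c_k$. Note that $\|f_j\|_q\leq2$ and that $\sum b_j^q\ll\sum c_k^q$. If $q\leq2$, we are done by the Littlewood--Paley inequality:
\[\|\Phi\|_q^q\ll\int\Big(\sum_j|\Delta_j\Phi|^2\Big)^{q/2}\leq\sum_j\|\Delta_j\Phi\|_q^q\ll\sum_jb_j^q.\]

Suppose that $q>2$. For nonnegative numbers $a_j$, telescoping and H\"older's inequality give
\[\Big(\sum_ja_j\Big)^q\leq q\sum_ka_k\Big(\sum_{j\leq k}a_j\Big)^{q-1}\ll\sum_{j\leq k}2^{\epsilon(k-j)/2}a_ka_j^{q-1},\]
where the last sum is over both indices. Since $f_j(t)\leq4f_j(s)$ whenever $|t-s|\leq2^{-j}$, we have $f_j^{q-1}\ll\omega_j*f_j^{q-1}$. For $j\leq k$, Lemma~\ref{lem:concentrate} therefore yields
\[\int f_kf_j^{q-1}\ll\int(\omega_j*f_k)f_j^{q-1}\ll\|\omega_j*f_k\|_q\ll2^{-\epsilon(k-j)}.\]
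Taking $a_j=b_jf_j$, we conclude that
\[\|\Phi\|_q^q\ll\sum_{j\leq k}2^{-\epsilon(k-j)/2}b_kb_j^{q-1}\ll\sum_jb_j^q.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: \textup{(iii)} implies \textup{(ii)}]
We first check completeness. Suppose that $F$ in $Y$ vanishes on $\Lambda$. By \eqref{eq:harnack} we have $N(z^*)\gg1/(1+|z|)$, so \eqref{eq:size} gives
\[\Big|\frac{F(z)}{G(z)}\Big|\ll\frac{1+|z|}{\rho(z)}\,\frac{|F(z)|}{\kappa(z)},\qquad z\in\Omega.\]
By the maximum principle, the entire function $F/G$ is a polynomial. Since $|F(z)|/\kappa(z)\to0$ as $y\to\infty$, this polynomial tends to $0$ along an unbounded sequence in $\Omega\cap\{|x|\leq y\}$. Hence $F=0$.

It remains to prove that the $S_n$ are uniformly bounded when $\Lambda$ is enumerated by nondecreasing modulus. We may assume that $r\coloneqq|\lambda_n|\geq10$. Starting from the disc $|z|<r$, we add the discs $B_{\lambda_k}$ with $k\leq n$ and remove the closures of those with $k>n$. Call the resulting domain $\mathcal{U}$ and its boundary $\Gamma$. Then $\Gamma$ lies in $\Omega$ and surrounds exactly $\lambda_1,\ldots,\lambda_n$. It consists of arcs of the circle $|z|=r$ and arcs of those $\partial B_\lambda$ that meet this circle.

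By Lemma~\ref{lem:sep}, the part of $\Gamma$ where $|y|\leq1$ has bounded length, and the part where $2^k\leq|y|\leq2^{k+1}$ has length $\ll2^k$. Also, $||x|-r|\leq2|y|$ on $\Gamma$ when $|y|\geq1$.

The $Y$-valued function $z\mapsto R_zF$ is meromorphic, with residue $-F(\lambda)G_\lambda$ at $\lambda$. Therefore
\begin{equation}\label{eq:contour}
S_nF=-\frac{1}{2\pi i}\int_\Gamma V_zF\,dz+\frac{1}{2\pi i}\int_\Gamma T_zF\,dz.
\end{equation}
The operators $V_z^\pm$ are entire in $z$, so we may move the first integral to $J\coloneqq\mathcal{U}\cap\R$. By \eqref{eq:volterra}, the first term in \eqref{eq:contour} is the transform of
\[\frac{1}{2\pi}\int_JF(x)e^{-ixt}\,dx,\qquad|t|<\pi.\]
The set $J$ differs from $(-r,r)$ by a set of bounded measure. By the M.~Riesz theorem, this term has norm $\ll\|F\|$.

In the second term, the part of $\Gamma$ with $|y|\leq1$ contributes $\ll\|F\|$ by Lemma~\ref{lem:resolvent}. The rest of $\Gamma$ splits into four parts, one in each quadrant. They are treated alike, so we consider the first quadrant and set $x_0=r$. The portion $\Gamma_k$ where $2^k<y\leq2^{k+1}$ lies in $Q_k$, and we let
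\[d\mu_k(z)\coloneqq N_k\frac{F(z)}{G(z)}\,dz\qquad\text{on }\Gamma_k.\]
The integral of $T_zF$ over the union of the $\Gamma_k$ is the transform of $\Phi\chi_{(-\pi,\pi)}$, with $\Phi$ as in Lemma~\ref{lem:synthesis}. If $F=\widehat{f}$, then \eqref{eq:size} and \eqref{eq:harnack} give
\[c_k\ll2^{k/p}\sup_{z\in\Gamma_k}e^{-\pi y}|F(z)|\leq2^{k/p}\int_0^{2\pi}|f(s-\pi)|e^{-2^ks}\,ds.\]
Hence $\sum c_k^q\ll\|F\|^q$ by \eqref{eq:hardy}, and Lemma~\ref{lem:synthesis} shows that $\|S_nF\|\ll\|F\|$. A complete system with uniformly bounded partial sum operators is a Schauder basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Suppose that $\E(\Lambda)$ is a basis. Then \eqref{eq:main} holds, and $\Lambda$ is separated by Lemma~\ref{lem:sep}. Since $\overline{G(\overline{z})}$ is also a generating function, we may take $G$ real on $\R$. Its type is $\pi$, by \eqref{eq:main} on the imaginary axis and the bound $N(z^*)\gg1/(1+|z|)$.

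It is therefore enough to show that \eqref{eq:main} is equivalent to \eqref{eq:half} for $y\geq1$, under the assumption that $\Lambda$ is separated and $G$ is real and of type $\pi$. Hadamard's factorization gives
\begin{equation}\label{eq:vertical}
\frac{|G(x+iy)|^2}{|G(x+iv)|^2}=\prod_{\lambda\in\Lambda}\frac{(x-\lambda)^2+y^2}{(x-\lambda)^2+v^2}.
\end{equation}
Take $v=|y|+2$. By separation, the factor of a point of $\Lambda$ nearest to $x$ is comparable to $(d(z)/\rho(z))^2$, and the product of the other factors is comparable to $1$. Thus
\[|G(z)|\asymp\frac{d(z)}{\rho(z)}|G(z^*+i)|.\]

The function $H(\zeta)/(\zeta-\overline{z^*})$ belongs to $H^2$ of the upper half-plane. It is outer, because it has no zeros there, it is analytic across $\R$, and $G$ has type $\pi$. Consequently,
\begin{equation}\label{eq:outer}
|G(z+i)|^2=e^{2\pi y}\exp\big((P_y*\log W)(x)\big),\qquad y>0.
\end{equation}
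Finally, Plancherel's theorem gives
\[N(z^*)^2=\frac{1}{2\pi}\int_{\R}\frac{|G(\xi)|^2}{|\xi-z^*|^2}\,d\xi\asymp\frac{(P_{\rho(z)}*W)(x)}{\rho(z)}.\]
Here the upper bound holds because $|G(\xi)|^2\leq W(\xi)$ by \eqref{eq:vertical}, and the lower bound holds because the $L^2$ means of an $H^2$ function decrease with the height. Since $\kappa(z)^2\asymp e^{2\pi\rho(z)}/\rho(z)$, the last three displays turn \eqref{eq:main} into \eqref{eq:half} at the height $\rho(z)$.
\end{proof}

To prove Theorem~\ref{thm:young}, we need a weight that satisfies \eqref{eq:half} but is too often small to satisfy $(A_2)$. As in \cite{BS23}, we work with an outer function whose values lie in a sector. The opening of the sector will control $\lambda_n-n$.

\begin{proof}[Proof of Theorem~\ref{thm:young}]
We may assume that $\varepsilon<1/4$. Let $b$ be a large integer, and set $\gamma\coloneqq\log2/\log b$ and $\alpha\coloneqq1-\gamma/2$. Let $E$ be the set of nonnegative integers whose digits in base $b$ are all $0$ or $1$. If $a$ is in $E$ and $r\geq1$, then the number of points of $E$ within distance $r$ of $a$ is comparable to $r^\gamma$.

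For $y\geq0$, define
\[D(z)\coloneqq\dist(z+i,E)\qquad\text{and}\qquad\Psi(z)\coloneqq\sum_{a\in E}\big(1-i(z-a)\big)^{-1/2}.\]
Every term of $\Psi$ has argument less than $\pi/4$ in absolute value. Grouping the terms dyadically by their distance from a point of $E$ nearest to $z$, we get
\[|\Psi(z)|\asymp\sum_{a\in E}|z+i-a|^{-1/2}\asymp D(z)^{\gamma-1/2}.\]
The function $h\coloneqq\Psi^{-\alpha/(1-2\gamma)}$ therefore satisfies $|h|^2\asymp D^\alpha$, and its argument $\nu$ satisfies $|\nu|\leq\pi/(4(1-2\gamma))$. We fix $b$ so large that $1/(4(1-2\gamma))<1/4+\varepsilon$ and put
\[\theta_n\coloneqq\frac{1}{\pi}\int_{n-1/2}^{n+1/2}\nu(t)\,dt,\qquad\lambda_n\coloneqq n+\theta_n.\]
Then $|\lambda_n-n|<1/4+\varepsilon$, and $\Lambda=\{\lambda_n\}$ is separated. The entire function
\[G(z)\coloneqq\sin(\pi z)\prod_{n\in\mathbb{Z}}\Big(1+\frac{\theta_n}{n-z}\Big)\exp\Big(-\frac{n\theta_n}{1+n^2}\Big)\]
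is real on $\R$, and its zeros are the simple zeros $\lambda_n$. For $y\geq1$, the sum $\sum|n-z|^{-2}$ is uniformly bounded, and so
\[\log\Big|\frac{G(z)}{\sin\pi z}\Big|=\operatorname{Re}\frac{1}{\pi}\int_{\R}\Big(\frac{1}{t-z}-\frac{t}{1+t^2}\Big)\nu(t)\,dt+O(1)=\log|h(z)|+O(1).\]
The last equality is the Schwarz representation of $\log h$, whose imaginary part is bounded. Hence
\[|G(z)|^2\asymp e^{2\pi y}D(z)^\alpha,\qquad y\geq1.\]

Formula \eqref{eq:vertical} holds for this $G$ by the product formula for the sine, so $|G(z)|\leq|G(x+i)|$ when $|y|\leq1$. Thus $G$ has type $\pi$ and $|G(\xi)|^2\ll(1+|\xi|)^\alpha$ on $\R$. Since $\alpha<1$, the Paley--Wiener theorem shows that $G$ is a generating function.

We have $W(\xi)\asymp D(\xi)^\alpha\leq(D(z)+|\xi-z|)^\alpha$. Using again that $\alpha<1$, and then that $D(z)\geq y$, we find from \eqref{eq:outer} that
\[(P_y*W)(x)\ll D(z)^\alpha+y^\alpha\ll D(z)^\alpha\asymp\exp\big((P_y*\log W)(x)\big).\]
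By Theorems~\ref{thm:real} and \ref{thm:main}, $\E(\Lambda)$ is a Schauder basis of $L^2$ when enumerated by increasing $|\lambda_n|$.

On the other hand, let $I=[-b^m,b^m]$. We have $W(\xi)\gg|\xi|^\alpha$ on the left half of $I$, and $W\asymp1$ within distance $1$ of each of the $2^m$ points of $E$ in $[0,b^m)$. Therefore
\[\Big(\frac{1}{|I|}\int_IW\Big)\Big(\frac{1}{|I|}\int_I\frac{1}{W}\Big)\gg b^{m\alpha}\,\frac{2^m}{b^m}=b^{m\gamma/2}.\]
So $W$ fails the $(A_2)$ condition, and $\E(\Lambda)$ is not a Riesz basis by Theorem~\ref{thm:pavlov}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
When $p\neq2$, the quantity $N(z^*)$ is not determined by the modulus of $G$ in any evident way. Some condition of this kind is to be expected, since even minimality requires $G(\zeta)/(\zeta-\lambda)$ to be the transform of an $L^q$ function. One may, however, replace $N(z^*)$ in \eqref{eq:main} by the $L^p(\R)$ norm of $G(\xi)/(\xi-z^*)$. By the Hausdorff--Young inequality, the resulting condition is sufficient for a basis when $p\leq2$ and necessary when $p\geq2$.

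Kadec's theorem and Theorem~\ref{thm:young} leave one case undecided.

\begin{problem}
Suppose that $\lambda_n$ is real and $|\lambda_n-n|\leq1/4$ for every integer $n$. If the functions $e_{\lambda_n}$ form a basis of $L^2$, must they form a Riesz basis?
\end{problem}

The two halves of the proof of Theorem~\ref{thm:main} differ in scope. Lemma~\ref{lem:rankone} uses only that the resolvent is a rank one perturbation of an operator with controlled norm, and this structure is present for systems of reproducing kernels in other spaces of entire functions. Our estimate of the partial sums, in contrast, relies on the Fourier transform and on the explicit form of $V_z$.

\begin{problem}
In which de Branges spaces does linear growth of the corresponding resolvent characterize the complete and minimal systems of reproducing kernels that can be arranged into a Schauder basis?
\end{problem}

\end{document}
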